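\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\clip}{\mathrm{clip}}

\newtheorem{lem}{Lemma}
\newtheorem{defn}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\title{Fingerprinting Lower Bounds Are Tight\\ for Every Selection Problem on Product Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fingerprinting is the main source of lower bounds for approximate differential privacy. Steinke and Ullman used it to show that selecting the $k$ largest of $d$ means takes $\Omega(\sqrt{k}\log d)$ samples, even from a product distribution. There, as elsewhere, the bound is known to be tight because it matches an algorithm designed for the problem at hand.

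We prove that on balanced product distributions the method is always tight. For every task whose loss is Lipschitz in the mean, the best fingerprinting attack determines the private sample complexity up to a constant factor, an additive $O(\log(d/\delta))$, and an arbitrarily small constant change in accuracy. It follows that on any product distribution one can privately select from any family of $N$ sets with $O(\sqrt{\log N\log d}+\log(d/\delta))$ samples, where the exponential mechanism uses $O(\log N)$. It also follows that the replicable sample complexity of every such task is essentially the square of its private sample complexity.

These results come from a converse to the fact that private algorithms memorize little. Any algorithm whose output carries $O(n)$ bits about its $n$ samples can be simulated privately with only logarithmic overhead. This holds on balanced product distributions, and on Gaussians with unknown mean and covariance in any dimension. The main step is a reverse hypercontractive inequality for deleting rows of a dataset.
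\end{abstract}

\section{Introduction}

This paper asks when the lower bounds that we know how to prove for differential privacy~\cite{DMNS06} are the true ones.

Consider a population $\cP_p$ on $\zo^d$ with independent coordinates and unknown mean $p$. We are given samples $X_1,\dots,X_n$, each the private data of one person, and a family $T$ of $k$-element subsets of $[d]$. The goal is to pick a set $t\in T$ for which $\sum_{j\in t}p^j$ is nearly as large as possible. For instance, the coordinates might be genetic traits and $T$ the biologically plausible combinations of traits. Or the coordinates might be edges of a graph and $T$ its matchings, paths or cliques of a given size.

Without privacy, $O(\log d)$ samples give error $k/10$ for every family. With privacy, the exponential mechanism~\cite{MT07} uses $O(\log|T|)$ samples, which can be as many as $k\log(d/k)$. When $T$ contains all $k$-sets, one can pick coordinates one at a time, and composition brings the cost down to about $\sqrt{k}\log d$. Steinke and Ullman~\cite{SU17} proved by a fingerprinting argument that this is optimal. For a general family there is no greedy algorithm to compose, and it has not been clear whether the algorithms or the lower bound technique is at fault.

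We show that the lower bound technique is never at fault. A \emph{task} is a finite set $T$ of answers together with a loss $L(t,p)$, defined for $p\in\Theta:=[1/4,3/4]^d$, such that
\[
|L(t,p)-L(t,q)|\le\|p-q\|_\infty .
\]
An algorithm $A$ is \emph{$\alpha$-accurate} if, for every $p\in\Theta$, it satisfies $L(A(X),p)\le\alpha$ with probability at least $2/3$ on samples from $\cP_p$. After scaling, tasks include selection, thresholding of means, and mean estimation in any norm dominated by $\ell_\infty$.

A \emph{fingerprinting attack} consists of a prior $\pi$ on $\Theta$ and vectors $\phi(t,p)\in\R^d$ with $\|\phi(t,p)\|_2\le1$. It draws $P$ from $\pi$, draws the rows of $X$ from $\cP_P$, and measures
\[
Z=\sum_{i}\big\langle\phi(A(X),P),\,X_i-P\big\rangle .
\]
The attack in~\cite{SU17} has this form, with a beta prior on $[0,1]^d$ and $\phi(t,p)=\one_t/\sqrt{k}$. Privacy forces $\E[Z]=O(\eps n)$, so a lower bound follows if accuracy forces $\E[Z]$ to be large. Let the \emph{fingerprinting number} $F(\alpha)$ be the supremum of those $h$ such that, for every sample size, a single attack has $\E[Z]\ge h$ against all $\alpha$-accurate algorithms of that size. Privacy plays no part in this definition.

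\begin{thm}[Fingerprinting is complete]\label{thm:complete}
Fix any task, any $\alpha$, and $\gamma,\eps,\delta\in(0,1]$.
\begin{enumerate}
\item If $\delta\le\eps/\sqrt d$, then every $\alpha$-accurate $(\eps,\delta)$-differentially private algorithm uses $n\ge F(\alpha)/(3\eps)$ samples.
\item There is an $(\alpha+\gamma)$-accurate $(\eps,\delta)$-differentially private algorithm with
\[
n=O\!\left(\frac1\eps\left(F(\alpha)\sqrt{\log(2/\gamma)}+\frac{\log(2d)}{\gamma^2}+\frac{\log(2/\delta)}{\gamma}\right)\right).
\]
\end{enumerate}
\end{thm}

The first part is the usual argument, and the second part is new. The hidden constant is absolute. For constant $\gamma$, it says that whenever a private algorithm fails to exist, a linear test statistic proves this, up to a constant factor and an additive $O(\log(d/\delta)/\eps)$.

\paragraph{Scope of the Guarantees.}
All our algorithms are private on every pair of neighboring datasets. Distributional assumptions enter only the accuracy guarantees. The algorithms are not computationally efficient. In Theorem~\ref{thm:complete}, the algorithm can be made to succeed with any constant probability below one.

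\subsubsection*{Application to Selection from Arbitrary Families}

Theorem~\ref{thm:complete} gives an algorithm whenever we can bound the power of all attacks, and this is often easy.

\begin{thm}\label{thm:selection}
For every nonempty family $T$ of $k$-subsets of $[d]$ and $\gamma,\eps,\delta\in(0,1]$, there is an $(\eps,\delta)$-differentially private algorithm with
\[
n=O\!\left(\frac1\eps\left(\frac{\sqrt{\log|T|\,\log(2d)\,\log(2/\gamma)}}{\gamma}+\frac{\log(2d)}{\gamma^2}+\frac{\log(2/\delta)}{\gamma}\right)\right)
\]
that, for every $p\in[0,1]^d$, outputs with probability at least $2/3$ a set $t\in T$ satisfying
$\sum_{j\in t}p^j\ge\max_{t'\in T}\sum_{j\in t'}p^j-\gamma k$.
\end{thm}

For constant $\gamma$ and $\eps$ this is $O(\sqrt{k}\log d+\log(1/\delta))$. So for $k\le d^{0.99}$, the lower bound of~\cite{SU17} is the worst case over \emph{all} families: no combinatorial constraint makes selection from a product distribution harder than top-$k$ selection.

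\subsubsection*{Application to Replicability}

A replicable algorithm~\cite{ILPS22} gives the same answer on two independent samples when it is run with the same coins $r$. Call $A$ \emph{replicably $\alpha$-accurate} if, for every $p\in\Theta$, with probability at least $2/3$ the answers $A(X;r)$ and $A(X';r)$ are equal and have loss at most $\alpha$.

\begin{thm}\label{thm:replicable}
For every task, a replicably $\alpha$-accurate algorithm needs at least $F(\alpha)^2/4$ samples. For every $\gamma\in(0,1]$, there is a replicably $(\alpha+\gamma)$-accurate algorithm with $O(F(\alpha)^2+\log(2d)/\gamma^2)$ samples.
\end{thm}

A quadratic gap between replicability and privacy is known for several individual problems~\cite{BGH23,HIKLY24,FLT26}. Theorems~\ref{thm:complete} and~\ref{thm:replicable} show that it occurs for all tasks. In particular, for constant $\gamma$ and $\eps$, a replicable algorithm with $n$ samples yields a private one with $O(\sqrt n+\log(d/\delta))$ samples.

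\subsection{Techniques}

Our results rest on a simulation theorem that needs no Lipschitz assumption and does not mention a loss. We measure how much an algorithm \emph{memorizes} about its sample by approximate max-information (Definition~\ref{def:mem}). For a fixed error parameter $\beta$, this is at most a constant times one plus the mutual information between sample and output.

\begin{thm}[Main Upper Bound]\label{thm:main}
Fix $\beta\in(0,1/2)$. Let $A$ be any algorithm on $n_0$ rows from $\zo^d$ with a countable set of outputs. For all $m\ge1$ and $\eps,\delta\in(0,1]$ there is an $(\eps,\delta)$-differentially private algorithm $M$ on
\[
n=O_\beta\!\left(\frac1\eps\Big(n_0+\sqrt{n_0m\log(2n_0m)}+\log(2d/\delta)\Big)\right)
\]
rows with the following property. If $p\in\Theta$ and $A$ memorizes at most $(m,\beta)$ on $\cP_p$, then the output distributions of $M$ and $A$ on samples from $\cP_p$ are within total variation distance $5\beta$.
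\end{thm}

\begin{thm}\label{thm:gauss}
Theorem~\ref{thm:main} also holds for rows in $\R^d$, with all Gaussians $\mathcal N(\theta,\Sigma)$ in place of the distributions $\cP_p$, with $7\beta$ in place of $5\beta$, and with
$n=O_\beta\big(\frac{n_0+m}{\eps}\log^{O(1)}\frac{2n_0m}{\eps\delta}\big)$.
The algorithm $M$ knows nothing about $\theta$ or $\Sigma$, and $n$ does not depend on $d$.
\end{thm}

A $(1,\delta)$-private algorithm on $n$ rows memorizes at most $(2n,2n\delta)$ (Lemma~\ref{lem:mem}). These theorems therefore characterize privacy for \emph{every} statistical problem in the two models. Take $\eps=1$ and $\delta\le\beta/(2n)$. Up to logarithmic terms and an $O(\beta)$ change in failure probability, the private sample complexity is the least $n$ at which the problem can be solved while memorizing $O(n)$ bits.

Some assumption on the population is necessary. Suppose it is uniform on an unknown $B$-element subset of a huge universe. Printing one row memorizes only $\log B$ nats. But a $(1,\delta)$-private algorithm prints one of its rows with probability at most $n(e/B+\delta)$, and it can hardly guess any other point of the support.

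\subsubsection*{Overview of the Analysis}

Given $s$ rows from a product distribution, we can make $n_0$ rows from the same distribution by subsampling each column independently. Let $w_t(X)$ be the probability that $A$ answers $t$ on this subsample. We show that, for most answers $t$, deleting \emph{any} $r$ rows, even rows chosen after seeing $t$, reduces $w_t(X)$ by a factor of at most $e^r$. A known mechanism turns this one-sided, typical-case property into privacy (Lemma~\ref{lem:privacy}).

To see why the property holds, condition on the column sums. They determine $w_t(X)$, and they leave each row random with independent coordinates. Each entry of a row has correlation about $\sqrt{n_0}/s$ with the subsample of its column. So for an answer that carries $m$ nats about the subsample, deleting one row should change $\log w_t$ by about $\sqrt{n_0m}/s$. The difficulty is the union bound over all sets of $r$ rows, which needs failure probability about $(r/s)^r$ with no dependence on $d$. A reverse hypercontractive inequality provides this (Lemma~\ref{lem:rhc}).

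For Theorem~\ref{thm:complete}, suppose that no attack is strong. By the minimax theorem, there is an accurate algorithm, perhaps using an enormous number of samples, that defeats all attacks at once. Its output probabilities, as functions of $p$, form a partition of unity on $\Theta$ whose ``surface area'' is $O(F(\alpha))$. We evaluate this partition at a rough estimate of $p$ computed from $n_0=O(\log d)$ rows. Gaussian isoperimetry shows that the resulting algorithm memorizes $m=O(1+F(\alpha)^2/n_0)$ nats, so $\sqrt{n_0m}$ is about $F(\alpha)$. Finally, because the loss can be checked on the data, we can afford to lose an exponentially small factor of weight. This replaces the logarithm in Theorem~\ref{thm:main} by $\log(2/\gamma)$.

\subsection{Relationship to Previous Lower Bounds and Algorithms}

Fingerprinting lower bounds for privacy go back to Bun, Ullman and Vadhan~\cite{BUV14}. The analytic form used here comes from~\cite{DSSUV15,SU17}, and it has been extended to exponential families and general score statistics~\cite{KMS22,CWZ23,LT24}. These works prove lower bounds, and establish tightness one problem at a time.

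That private algorithms have small max-information was shown in~\cite{DFHPRR15,RRST16}. Closest to our work, Feldman, Lyu and Talwar~\cite{FLT26} prove lower bounds on memorization for mean estimation, top-$k$ selection and Gaussian PCA, and deduce private and replicable lower bounds from them. Theorems~\ref{thm:main} and~\ref{thm:gauss} are a converse: in these models, memorization is the only obstacle to privacy. Bun et al.~\cite{BGH23} relate privacy, replicability and max-information for arbitrary populations, with polynomial changes in sample size. Hopkins et al.~\cite{HIKLY24} connect replicable mean estimation to tilings of small surface area, and the proof of Theorem~\ref{thm:replicable} follows that idea.

Other general routes to private algorithms start from robust estimators~\cite{HKMN23,AUZ23} or from stability under deletions~\cite{GKK23,LRSS25}. The mechanism in Lemma~\ref{lem:privacy} is the truncated exponential mechanism of Dharangutte and Sanyal~\cite{DS26}, to which we add a discount per deleted row and an option to abstain. Our contribution is the proof that low memorization supplies the weight that this mechanism needs. Reverse hypercontractivity is due to Borell~\cite{Bor82}; see~\cite{MOS13} for general product spaces. In the Gaussian case we use a sampling theorem of Klartag and Regev~\cite{KR11} instead.

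We prove a version of Theorem~\ref{thm:selection} for Gaussians with arbitrary unknown correlations (Corollary~\ref{cor:gauss}). We have not been able to prove it for arbitrary populations on $\zo^d$, and we leave that case open.

\section{Preliminaries}

\subsection{Notational Conventions}

Subscripts index rows and superscripts index coordinates. A dataset $x$ has $|x|$ rows and mean $\bar x$. We write $x_I$ for the rows in $I$ and $x_{-D}$ for the rows outside $D$. Logarithms are natural. The letters $c,C$ denote positive absolute constants, and $C_\beta$ depends only on $\beta$. The map $\clip$ moves each coordinate to the nearest point of $[1/4,3/4]$. We extend every loss to $\R^d$ by $L(t,q):=L(t,\clip(q))$, which keeps it Lipschitz.

For $f>0$ and $q\ne0$, let $\|f\|_q=\E[f^q]^{1/q}$. We use the reverse H\"older inequality
\begin{equation}\label{eq:holder}
\E[fg]\ge\|f\|_{1-\theta}\,\|g\|_{-(1-\theta)/\theta}\qquad(0<\theta<1),
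\end{equation}
and Minkowski's inequality: for independent $Y,V$ and nonzero exponents $q<r$,
\begin{equation}\label{eq:mink}
\big\|\,\|f\|_{L^r(Y)}\big\|_{L^q(V)}\ge\big\|\,\|f\|_{L^q(V)}\big\|_{L^r(Y)}.
\end{equation}

\subsection{Differential Privacy and Memorization}

An algorithm $M$ is \emph{$(\eps,\delta)$-differentially private}~\cite{DMNS06} if $\Pr[M(x)\in E]\le e^\eps\,\Pr[M(x')\in E]+\delta$ for all events $E$ and all $x,x'$ that differ in one row.

\begin{defn}[Approximate max-information~\cite{DFHPRR15}]\label{def:mem}
Let $Y$ consist of independent rows from $\cP$. Put $a_t(y)=\Pr[A(y)=t]$ and $\mu_t=\E[a_t(Y)]$. We say that $A$ \emph{memorizes at most $(m,\beta)$ on $\cP$} if
\[
\sum_t\E\big[\min\{a_t(Y),e^m\mu_t\}\big]\ge1-\beta .
\]
\end{defn}

\begin{lem}\label{lem:mem}
If the mutual information between $Y$ and $A(Y)$ is at most $J$, then $A$ memorizes at most $((J+1)/\beta,\beta)$ for every $\beta>0$. A $(1,\delta)$-differentially private algorithm on $n$ rows memorizes at most $(2n,2n\delta)$ on every $\cP$.
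\end{lem}
\begin{proof}
Let $\imath=\log(a_t(Y)/\mu_t)$ for $t=A(Y)$. It suffices to show $\Pr[\imath>m]\le\beta$. The negative part of $\imath$ has mean at most $1$, so the first claim follows from Markov's inequality.

For the second, let $a^{(i)}_t=\E[a_t(Y)\mid Y_1,\dots,Y_i]$ and $E=\{t:a^{(i)}_t>e^2a^{(i-1)}_t\}$. Privacy gives
$a^{(i)}(E)\le e\,a^{(i-1)}(E)+\delta\le a^{(i)}(E)/e+\delta$.
Thus $a^{(i)}(E)\le2\delta$, and we take a union bound over $i$.
\end{proof}

\subsection{Gaussian Isoperimetry}

\begin{lem}\label{lem:iso}
Let $H$ be a Lipschitz function of a standard Gaussian vector, with values in $[0,1]$. Then $\E|H-\E H|\le\sqrt{\pi/2}\;\E\|\nabla H\|_2$, and for every $m\ge4$,
\[
\E\big[(H-e^m\,\E H)_+\big]\le\E\|\nabla H\|_2/\sqrt m .
\]
\end{lem}
\begin{proof}
The first inequality is the Gaussian $L^1$ Poincar\'e inequality~\cite{Led96}. For the second, let $\xi$ be a standard normal variable with density $\varphi$, and let $u>e^m\,\E H$. Then $\Pr[H>u]\le e^{-m}\le\Pr[\xi\ge\sqrt m]$, where the last step uses $m\ge4$. So $\Pr[H>u]$ is either zero or equal to $\Pr[\xi\ge y]$ for some $y\ge\sqrt m$. By the Gaussian isoperimetric inequality~\cite{Led96}, the boundary of $\{H>u\}$ has Gaussian surface measure at least $\varphi(y)\ge y\,\Pr[\xi\ge y]\ge\sqrt m\,\Pr[H>u]$. Integrate over $u$ and apply the co-area formula.
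\end{proof}

\section{Proof of the Main Upper Bound (Theorem~\ref{thm:main})}\label{sec:main}

We first describe a mechanism that is private for any choice of weights. We then show that an algorithm with low memorization supplies weights on which the mechanism is accurate.

\subsection{Privacy via Shared Weight}

Fix integers $s>R\ge1$ and $n\ge s$, and a number $\eta>0$. Suppose that for each dataset $x$ with $s-R\le|x|\le s$ we have weights $w_t(x)\ge0$ with $\sum_tw_t(x)\le1$. Define
\[
\psi_t(x)=\min\big\{e^{|D|}\,w_t(x_{-D})\;:\;|x|-|D|\ge s-R\big\}.
\]
Let $I\subseteq[n]$ be a uniformly random set of size $s-j$, where $j\in\{0,\dots,R\}$ is chosen with probability proportional to $2^{-j}$. For a dataset $x$ with $n$ rows, put
\[
u_t(x)=\E_I[\psi_t(x_I)],\qquad U(x)=\sum_tu_t(x)\le1 .
\]
The mechanism $M$ outputs $t$ with probability $u_t(x)/(\eta+U(x))$, and otherwise outputs $\bot$.

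\begin{lem}[Variant of~\cite{DS26}]\label{lem:privacy}
If $\eps\le1$ and $n\ge12s/\eps$, then $M$ is $(\eps,\,3\cdot2^{-R}/\eta)$-differentially private.
\end{lem}
\begin{proof}
Let $x,x'$ differ in row $i$. If $i\notin J$ and $s-R\le|J|<s$, then $\psi_t(x_{J\cup\{i\}})\le e\,\psi_t(x_J)$ by the definition of $\psi$. For such $J$ we also have
\[
\frac{\Pr[I=J\cup\{i\}]}{\Pr[I=J]}=\frac{2(|J|+1)}{n-|J|}\le\frac{2s}{n-s}\le\frac{\eps}{2e}.
\]
Let $v_t=\sum_{J\not\ni i}\Pr[I=J]\,\psi_t(x_J)$, which is the same for $x$ and $x'$. Pairing $J\cup\{i\}$ with $J$ gives
\[
v_t\le u_t(x)\le(1+\eps/2)\,v_t+b_t ,
\]
where $b_t$ accounts for the unpaired sets, which have size $s-R$. Thus $\sum_tb_t\le\tau:=2^{-R}$.

Give $\bot$ weight $\eta$ and set $\rho=e^{\eps/2}$. The weight of any event under $x$ is at most $\rho$ times its weight under $x'$, plus $\tau$. By symmetry, $\eta+U(x')\le(\rho+\tau/\eta)(\eta+U(x))$. Hence
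\[
\Pr[M(x)\in E]\le\rho\,(\rho+\tau/\eta)\,\Pr[M(x')\in E]+\tau/\eta\le e^\eps\,\Pr[M(x')\in E]+3\tau/\eta .\qedhere
\]
\end{proof}

\subsection{Stability via Reverse Hypercontractivity}

For a binary dataset $x$ with at least $n_0$ rows, let $\nu_x$ be the distribution on $\zo^{n_0\times d}$ obtained by drawing $n_0$ entries without replacement from each column, independently across columns. Define
\[
\K a(x)=\E_{Y\sim\nu_x}[a(Y)].
\]
This depends only on $|x|$ and the column sums of $x$. If the rows of $X$ are drawn from $\cP_p$ and $Y\sim\nu_X$, then $Y$ consists of $n_0$ independent rows from $\cP_p$.

\subsubsection{Deleting One Row}

\begin{lem}\label{lem:rhc}
Let $X$ be uniform among the binary matrices with $s\ge32n_0$ rows and prescribed column sums in $[s/8,7s/8]$. Let $V=X_1$ and $Y\sim\nu_{X_{-\{1\}}}$, so that $Y$ has marginal distribution $\nu_X$. If $q>0$ and $2^{12}(1+q)\,n_0/s^2\le\theta<1$, then every $g\ge0$ satisfies
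\[
\big\|\E[g(Y)\mid V]\big\|_{-q}\ge\|g(Y)\|_{1-\theta}.
\]
\end{lem}
\begin{proof}
By continuity we may assume $g>0$. We begin with $d=1$. Let $\bar p\in[1/8,7/8]$ be the mean of the column and let $v=n_0/s^2$. Then
\[
\E[V\mid Y]=\bar p+W,\qquad W=\frac{n_0\bar p-\sum_iY_i}{s-n_0}.
\]
We have $|W|\le1/31$. Hoeffding's bound for sampling without replacement~\cite{Hoe63} gives $\E[e^{yW}]\le e^{y^2v/2}$ for all real $y$. Averaging this over a Gaussian $y$ gives
\[
\E[e^{\tau W^2}]\le(1-2\tau v)^{-1/2}\le e^{2\tau v}\qquad\text{whenever }0\le\tau v\le1/4.
\]

Put $q^*=q/(1+q)$ and $\kappa=(1-\theta)/\theta$. We claim that every $b:\zo\to(0,\infty)$ satisfies
\begin{equation}\label{eq:dual}
\big\|\E[b(V)\mid Y]\big\|_{-\kappa}\ge\|b(V)\|_{q^*}.
\end{equation}
Normalize so that $\E[b]=1$. Then $b=1+\zeta(V-\bar p)$ with $|\zeta|\le8$ and $b\le8$, and $\E[b\mid Y]=1+\zeta W$. Taylor's theorem on $(0,8]$ gives
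\[
b^{q^*}\le1+q^*(b-1)-\frac{q^*(1-q^*)}{128}(b-1)^2 .
\]
Since $\E[(b-1)^2]\ge\zeta^2/16$, it follows that
\[
\log\|b\|_{q^*}\le-\frac{\zeta^2}{2^{11}(1+q)} .
\]
For the other side of~\eqref{eq:dual}, note that $|\zeta W|\le1/2$, so $-\log(1+\zeta W)\le-\zeta W+\zeta^2W^2$. Also $2\kappa\zeta^2v\le128v/\theta\le1/4$. By Cauchy--Schwarz,
\[
\E\big[(1+\zeta W)^{-\kappa}\big]\le\E\big[e^{-2\kappa\zeta W}\big]^{1/2}\,\E\big[e^{2\kappa\zeta^2W^2}\big]^{1/2}\le e^{\kappa(\kappa+2)\zeta^2v}.
\]
As $\kappa+2\le2/\theta$, we obtain
\[
\log\|1+\zeta W\|_{-\kappa}\ge-\frac{2\zeta^2v}{\theta}\ge-\frac{\zeta^2}{2^{11}(1+q)},
\]
which proves~\eqref{eq:dual}.

Now take $f=\E[g\mid V]$ and $b=f^{-1-q}$. By~\eqref{eq:holder} and~\eqref{eq:dual},
\[
\|f\|_{-q}\,\|b\|_{q^*}=\E[fb]=\E\big[g\,\E[b\mid Y]\big]\ge\|g\|_{1-\theta}\,\|b\|_{q^*}.
\]
This settles $d=1$.

For larger $d$, the pairs $(Y^j,V^j)$ are independent across columns. Split the columns into two groups $(Y',V')$ and $(Y'',V'')$, and let $f=\E[g\mid Y',V'']$. By induction for the first group, then~\eqref{eq:mink}, then induction for the second group,
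\[
\big\|\E[g\mid V',V'']\big\|_{-q}
\ge\big\|\,\|f\|_{L^{1-\theta}(Y')}\big\|_{L^{-q}(V'')}
\ge\big\|\,\|f\|_{L^{-q}(V'')}\big\|_{L^{1-\theta}(Y')}
\ge\|g\|_{1-\theta}.\qedhere
\]
\end{proof}

\subsubsection{Deleting Many Rows}

\begin{lem}\label{lem:many}
Let $X$ be uniform among the binary matrices with $s\ge40n_0$ rows and prescribed column sums in $[s/5,4s/5]$. Fix a set $D$ of $r\le s/20$ rows. Let $q\ge1$ and $\Delta=2^{14}q\,n_0/s^2$, and suppose that $r\Delta\le1/2$. If $0\le a\le e^m$ and $\K a(X)=1$, then
\[
\E\big[\K a(X_{-D})^{-q}\big]\le e^{2qr\Delta m}.
\]
\end{lem}
\begin{proof}
Delete the rows of $D$ one at a time. Given the rows already deleted, the remaining matrix $X'$ is uniform among those with its column sums. It has at least $0.95s\ge32n_0$ rows, and its column means lie in $[1/8,7/8]$. Let $X''$ be the matrix after one more deletion.

For $1/2+\Delta\le\sigma\le1$, apply Lemma~\ref{lem:rhc} with $g=a^\sigma$, with $q/\sigma$ in place of $q$, and with $\theta=\Delta/\sigma$. Its hypothesis holds because $\Delta\ge2^{12}(\sigma+q)\,n_0/(0.95s)^2$. The conclusion, conditionally on the earlier deletions, is
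\[
\E\Big[\big(\K(a^\sigma)(X'')\big)^{-q/\sigma}\Big]\le\big(\K(a^{\sigma-\Delta})(X')\big)^{-q/(\sigma-\Delta)}.
\]
Use this with $\sigma=1$ for the last deletion, with $\sigma=1-\Delta$ for the one before, and so on. We get
\[
\E\big[\K a(X_{-D})^{-q}\big]\le\big(\K(a^{1-r\Delta})(X)\big)^{-q/(1-r\Delta)}.
\]
Finally $a^{1-r\Delta}\ge e^{-r\Delta m}a$ and $1-r\Delta\ge1/2$.
\end{proof}

The next statement is the form that we use. Theorem~\ref{thm:main} needs only $\lambda=0$, while Theorem~\ref{thm:complete} takes $\lambda$ proportional to $s$.

\begin{prop}\label{prop:stable}
Let $\beta\in(0,1/2)$, $m\ge1$ and $0\le\lambda\le s/2$. Let $\mu$ be a probability vector, and let $\tilde a_t$ be functions on $\zo^{n_0\times d}$ with $0\le\tilde a_t\le e^m\mu_t$ and $\sum_t\tilde a_t\le1$. Call $t$ \emph{stable for $x$} if
\[
\K\tilde a_t(x_{-D})\ge e^{-\lambda-|D|}\,\K\tilde a_t(x)\qquad\text{whenever }|D|\le|x|/20 .
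\]
Suppose that
\begin{equation}\label{eq:size}
s\ge C_\beta\big(n_0+\log(2d)\big)\qquad\text{and}\qquad s^2\ge C_\beta\,n_0m\log\frac{2s}{1+\lambda}.
\end{equation}
If $X$ consists of $s$ rows from $\cP_p$ with $p\in\Theta$, then
\[
\E\Big[\sum_{t\text{ not stable for }X}\K\tilde a_t(X)\Big]\le3\beta .
\]
\end{prop}
\begin{proof}
With probability at least $1-\beta$, all column sums lie in $[s/5,4s/5]$. Condition on such column sums. Then each $\K\tilde a_t(X)$ is a constant, and $X$ is uniform. The answers with $\K\tilde a_t(X)\le\beta\mu_t$ contribute at most $\beta$ in total. It remains to show that every other answer $t$ is stable with probability at least $1-\beta$.

The function $a=\tilde a_t/\K\tilde a_t(X)$ is at most $e^{m'}$, where $m'=m+\log(1/\beta)$. For $1\le r\le s/20$ choose
\[
q=2\log\frac{2es}{\beta(r+\lambda)},\qquad\Delta=2^{14}q\,n_0/s^2 .
\]
Since $rq\le C_\beta s$, the first condition in~\eqref{eq:size} gives $r\Delta\le1/2$. The second gives $2\Delta m'\le1/2$. By Lemma~\ref{lem:many} and Markov's inequality, each set $D$ of size $r$ satisfies
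\[
\Pr\big[\K a(X_{-D})<e^{-\lambda-r}\big]\le e^{-q(\lambda+r)+qr/2}\le\left(\frac{\beta(r+\lambda)}{2es}\right)^{r+\lambda}.
\]
The function $y\mapsto(es/y)^y$ increases on $(0,s]$, so there are at most $(es/r)^r\le(es/(r+\lambda))^{r+\lambda}$ such sets. The total failure probability is at most $\sum_{r\ge1}(\beta/2)^r\le\beta$.
\end{proof}

\subsection{Putting it Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a_t(y)=\Pr[A(y)=t]$. Run the mechanism of Lemma~\ref{lem:privacy} with
\[
w_t=\K a_t,\qquad\eta=\beta,\qquad R=\lceil\log_2(3/(\beta\delta))\rceil,\qquad n=\lceil12s/\eps\rceil .
\]
It is $(\eps,\delta)$-differentially private. Choose $s\ge21R$ so that~\eqref{eq:size} holds with $\lambda=0$ for every size from $s-R$ to $s$. This is possible with $s=O_\beta\big(n_0+\sqrt{n_0m\log(2n_0m)}+\log(2d/\delta)\big)$.

Fix $p$ as in the theorem. Let $\mu_t=\E[a_t(Y)]$ and $\tilde a_t=\min\{a_t,e^m\mu_t\}$, so that $\sum_t\E[\K\tilde a_t(X_I)]\ge1-\beta$. We have $R\le|I|/20$, so if $t$ is stable for $X_I$ then $\psi_t(X_I)\ge\K\tilde a_t(X_I)$. Proposition~\ref{prop:stable} now gives $\E[U(X)]\ge1-4\beta$.

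Since $\psi_t\le\K a_t$, we have $\E[u_t(X)]\le\mu_t$. Since $U\le1$, we have $\Pr[M(X)=t]\ge\E[u_t(X)]/(1+\beta)$. Therefore
\[
\sum_t\min\big\{\mu_t,\Pr[M(X)=t]\big\}\ge\frac{1-4\beta}{1+\beta}\ge1-5\beta .\qedhere
\]
\end{proof}

\section{Using our Upper Bound}

We now prove Theorems~\ref{thm:complete}, \ref{thm:selection} and~\ref{thm:replicable}. The Gaussian results are in Appendix~\ref{sec:gauss}.

\subsection{Application to Lipschitz Tasks}

\subsubsection{The Fingerprinting Number as a Surface Area}

For an algorithm $A$ on $N$ rows from $\cP_p$, define
\[
\mu_t(p)=\Pr[A(X)=t],\qquad
z_t(p)=\E\Big[\one\{A(X)=t\}\sum_i(X_i-p)\Big],\qquad
G_A(p)=\sum_t\|z_t(p)\|_2 .
\]
Differentiating the likelihood gives the fingerprinting identity (see~\cite[Lemma~9]{SU17}):
\begin{equation}\label{eq:identity}
z_t^j(p)=p^j(1-p^j)\,\partial_j\mu_t(p).
\end{equation}
We also need a standard bound. For a unit vector $\phi$, the variable $S=\sum_i\langle\phi,X_i-p\rangle$ has $\E[e^{yS}]\le e^{y^2N/8}$. So for any event $E$, Jensen's inequality gives $y\,\E[S\mid E]\le y^2N/8+\log(1/\Pr[E])$. Optimizing over $y$ and $\phi$,
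\begin{equation}\label{eq:levelone}
\Big\|\E\Big[\one_E\sum_i(X_i-p)\Big]\Big\|_2\le\Pr[E]\sqrt{\tfrac N2\log\tfrac1{\Pr[E]}} .
\end{equation}

\begin{lem}\label{lem:minimax}
$F(\alpha)=\inf_A\max_{p\in\Theta}G_A(p)$, where $A$ ranges over the $\alpha$-accurate algorithms of all sample sizes.
\end{lem}
\begin{proof}
Fix a sample size. The $\alpha$-accurate algorithms form a compact convex subset of a finite-dimensional space, which we may assume is nonempty. Let an opponent choose $p\in\Theta$ and vectors $\phi_t$ in the unit ball, and receive $\sum_t\langle\phi_t,z_t(p)\rangle$. This payoff is continuous and is linear in $A$. Its maximum over the $\phi_t$ is $G_A(p)$. By the minimax theorem, the best mixed strategy guarantees exactly $\min_A\max_pG_A(p)$. Replacing each $\phi_t$ by its conditional mean given $p$ turns a mixed strategy into an attack with the same payoffs. Now take the infimum over sample sizes.
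\end{proof}

\begin{lem}\label{lem:partition}
If $F(\alpha)<\infty$ and $\gamma\in(0,1]$, there are smooth functions $f_t$, $t\in T$, such that at every $p\in\Theta$:
\begin{enumerate}
\item $(f_t(p))_{t\in T}$ is a probability vector;
\item $f_t(p)=0$ whenever $L(t,p)>\alpha+\gamma$;
\item $\sum_t\|\nabla f_t(p)\|_2\le G$, where $G=O(F(\alpha)+1/\gamma)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:minimax} and~\eqref{eq:identity}, some $\alpha$-accurate algorithm has $\sum_t\|\nabla\mu_t\|_2\le\frac{16}3(F(\alpha)+1)$ on $\Theta$. Take the function of $L(t,\cdot)$ that falls linearly from $1$ to $0$ as the loss goes from $\alpha+\gamma/3$ to $\alpha+2\gamma/3$, and mollify it at $\ell_\infty$-radius $\gamma/3$. The result $\chi_t$ equals $1$ where the loss is at most $\alpha$, vanishes where it exceeds $\alpha+\gamma$, and has $\|\nabla\chi_t\|_2\le\|\nabla\chi_t\|_1\le3/\gamma$.

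By accuracy, $S=\sum_t\mu_t\chi_t$ is at least $2/3$ on $\Theta$. Set $f_t=\mu_t\chi_t/S$. Then
\[
\sum_t\|\nabla f_t\|_2\le\frac2S\sum_t\|\nabla(\mu_t\chi_t)\|_2\le16(F(\alpha)+1)+9/\gamma .\qedhere
\]
\end{proof}

To apply Gaussian isoperimetry to binary data, we use an estimator in the style of Huber~\cite{Hub17}.

\begin{lem}\label{lem:estimator}
For each integer $h\ge1$ there is a randomized estimator $\hat p$, from $8h$ rows to $\Theta$, with the following properties on $\cP_p$ for each $p\in\Theta$.
\begin{enumerate}
\item The law of $\hat p$ is within total variation distance $de^{-h/4}$ of the law of $\Psi(\xi)$. Here $\xi$ is a standard Gaussian vector, and the map $\Psi$ takes values in $\Theta$ and is $(2/\sqrt h)$-Lipschitz in the Euclidean norms.
\item For $\gamma\in(0,1]$, $\Pr[\|\hat p-p\|_\infty>\gamma]\le3de^{-c\gamma^2h}$.
\end{enumerate}
\end{lem}
\begin{proof}
Attach an independent exponential variable of mean one to each entry. Let $\Gamma^j$ be the sum of these variables in column $j$, up to and including the $h$-th entry equal to $1$. Put $\hat p^j=\clip(h/\Gamma^j)$. If the column has fewer than $h$ ones, which has probability at most $e^{-h/4}$, put $\hat p^j=1/4$.

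With an infinite column, $\Gamma^j$ would be the $h$-th arrival time of a Poisson process of rate $p^j$. That is, it would have the law of $\|\xi^j\|_2^2/(2p^j)$ for a standard Gaussian $\xi^j\in\R^{2h}$. So take
\[
\Psi^j(\xi)=\clip\big(2hp^j/\|\xi^j\|_2^2\big).
\]
Where no clipping occurs we have $\|\xi^j\|_2^2\ge2h/3$, and the gradient has norm $2\Psi^j/\|\xi^j\|_2\le2/\sqrt h$. Different coordinates use disjoint variables, which proves the first claim. The second follows from the concentration of $\|\xi^j\|_2^2$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:complete}}

\begin{proof}[Proof of part 1]
We follow~\cite{SU17}. Fix an attack and a value $p$ of the mean. Let $Z_i=\langle\phi(A(X),p),X_i-p\rangle$. Define $Z_i'$ in the same way, but with row $i$ of the input to $A$ replaced by a fresh sample. Then $\E[Z_i']=0$ and $\E|Z_i'|\le1/2$, and both variables are bounded by $\sqrt d$. Applying privacy to the positive and negative parts,
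\[
\E[Z_i]\le(e^\eps-e^{-\eps})/4+2\delta\sqrt d\le3\eps .
\]
So every attack has $\E[Z]\le3\eps n$, and $F(\alpha)\le3\eps n$.
\end{proof}

\begin{proof}[Proof of part 2]
After rescaling $\gamma$, it is enough to achieve accuracy $\alpha+5\gamma$. Let $\beta=1/100$.

\emph{An algorithm with low memorization.}
Take $f_t$ and $G$ from Lemma~\ref{lem:partition}. Take $\hat p$ from Lemma~\ref{lem:estimator}, with $h=\lceil C\log(2d)/\gamma^2\rceil$ large enough that both error probabilities there are at most $\beta$. Put
\[
n_0=8h,\qquad a_t(y)=\E[f_t(\hat p(y))],\qquad m=4+\frac{4G^2}{\beta^2h}.
\]
Fix $p\in\Theta$, and let $Y$ be $n_0$ rows from $\cP_p$. Define $H_t=f_t\circ\Psi$, $\mu_t=\E[H_t]$ and $\tilde a_t=\min\{a_t,e^m\mu_t\}$. We have $\sum_t\E\|\nabla H_t\|_2\le2G/\sqrt h$. By concavity of the minimum and Lemmas~\ref{lem:estimator} and~\ref{lem:iso},
\[
\sum_t\E[\tilde a_t(Y)]\ge\sum_t\E\big[\min\{H_t,e^m\mu_t\}\big]-\beta\ge1-\frac{2G}{\sqrt{hm}}-\beta\ge1-2\beta .
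\]
Call $t$ \emph{good} if $L(t,p)\le\alpha+2\gamma$. When $\|\hat p-p\|_\infty\le\gamma$, only good answers have $f_t(\hat p)>0$. Hence
\begin{equation}\label{eq:goodmass}
\sum_{t\text{ good}}\E[\tilde a_t(Y)]\ge1-3\beta .
\end{equation}

\emph{The private algorithm.}
Let
\[
s=\left\lceil C\left(G\sqrt{\log(2/\gamma)}+\frac{\log(2d)}{\gamma^2}+\frac{\log(2/\delta)}{\gamma}\right)\right\rceil,\quad
R=\left\lfloor\frac{\gamma s}{21}\right\rfloor,\quad
\lambda=\frac{\gamma^2s}{50},\quad
\eta=\beta e^{-\lambda}.
\]
Run the mechanism of Lemma~\ref{lem:privacy} on $n=\lceil12s/\eps\rceil$ rows with
\[
w_t(x)=\K a_t(x)\cdot\one\{L(t,\bar x)\le\alpha+4\gamma\},
\]
and replace $\bot$ by an arbitrary answer. None of this depends on $p$. Since $R\log2-\lambda\ge\gamma s/100-1$, we have $3\cdot2^{-R}/\eta\le\delta$. So the algorithm is $(\eps,\delta)$-differentially private.

\emph{It rarely abstains.}
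We have $n_0m=O(h+G^2)$ and $2s/(1+\lambda)\le100/\gamma^2$. So~\eqref{eq:size} holds for all sizes from $s-R$ to $s$ if $C$ is large enough. Let $\mathcal E$ be the event that $\|\overline{X_I}-p\|_\infty\le\gamma$. By Hoeffding's inequality, it fails with probability at most $2de^{-\gamma^2s}\le\beta\eta$.

Deleting at most $R$ rows of $X_I$ moves its mean by at most $\gamma$. So on $\mathcal E$, every good answer passes the test in $w_t$ on every dataset that appears in the definition of $\psi_t(X_I)$. It follows that $\sum_t\psi_t(X_I)\ge e^{-\lambda}Q$, where
\[
Q=\one_{\mathcal E}\sum_{t\text{ good and stable for }X_I}\K\tilde a_t(X_I)\in[0,1].
\]
By~\eqref{eq:goodmass} and Proposition~\ref{prop:stable}, $\E[Q]\ge1-7\beta$. By Markov's inequality, with probability at least $1-14\beta$ over $X$ we have $\E_I[Q]\ge1/2$, and hence $U(X)\ge e^{-\lambda}/2$. So the mechanism outputs $\bot$ with probability at most $14\beta+2\beta$.

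\emph{It rarely errs.}
If $L(t,p)>\alpha+5\gamma$, then $\psi_t(X_I)=0$ on $\mathcal E$. The expected total of $u_t(X)$ over all such answers is therefore at most $\beta\eta$. The normalizing factor is at least $\eta$, so one of them is output with probability at most $\beta$.

Altogether the algorithm succeeds with probability at least $1-17\beta>2/3$.
\end{proof}

\subsection{Application to Selection from Arbitrary Families}

\begin{proof}[Proof of Theorem~\ref{thm:selection}]
Flip every entry independently with probability $1/4$. This acts on each row separately, and it changes the mean to $q=\frac14\one+\frac12p\in\Theta$. Consider the task with loss
\[
L(t,q)=\frac1{2k}\Big(\max_{t'\in T}\sum_{j\in t'}q^j-\sum_{j\in t}q^j\Big).
\]
Accuracy $\gamma/4$ for this task gives error $\gamma k$ with respect to $p$.

The non-private algorithm that minimizes $L(t,\bar X)$ is $(\gamma/8)$-accurate with $N=O(\log(2d)/\gamma^2)$ rows. By~\eqref{eq:levelone} and Jensen's inequality, at every point of $\Theta$ it has
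\[
G_A\le\sum_t\mu_t\sqrt{\tfrac N2\log\tfrac1{\mu_t}}\le\sqrt{\tfrac N2\log|T|}.
\]
So Lemma~\ref{lem:minimax} gives $F(\gamma/8)=O(\sqrt{\log|T|\log(2d)}/\gamma)$. Apply Theorem~\ref{thm:complete} with slack $\gamma/8$.
\end{proof}

The bound on $G_A$ uses nothing about the loss, so the same argument applies to every task.

\subsection{Application to Replicability}

\begin{proof}[Proof of Theorem~\ref{thm:replicable}]
For the lower bound we use the agreement test of~\cite{FLT26}. Let $A$ be replicably $\alpha$-accurate on $N$ rows. Let $B$ run $A$ on two samples with the same coins, and output the common answer if there is one and a fixed answer otherwise. Then $B$ is $\alpha$-accurate.

Fix $p$ and the coins, and let $\omega_t$ be the probability that one run gives $t$. Apply~\eqref{eq:levelone}, with $2N$ rows, to the event that both runs give $t$. The corresponding vector has norm at most $\omega_t^2\sqrt{2N\log(1/\omega_t)}\le\omega_t\sqrt N$. The vector for the event that the runs disagree is minus the sum of these vectors. Averaging over the coins gives $G_B(p)\le2\sqrt N$, so $F(\alpha)\le2\sqrt N$ by Lemma~\ref{lem:minimax}.

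For the upper bound, take $f_t$ and $G$ from Lemma~\ref{lem:partition}, and take $\hat p$ from Lemma~\ref{lem:estimator} with $h=\lceil C(G^2+\log(2d)/\gamma^2)\rceil$. Draw the answer from $(f_t(\hat p))_t$ by correlated sampling~\cite{KT02}. Under this rule, two runs with the same coins disagree with probability at most twice the total variation distance between their two distributions. With $H_t=f_t\circ\Psi$, Lemma~\ref{lem:iso} bounds the expected distance by
\[
\sum_t\E|H_t-\E H_t|+2de^{-h/4}\le\sqrt{2\pi}\,G/\sqrt h+2de^{-h/4}\le1/10 .
\]
The loss is at most $\alpha+2\gamma$ whenever $\|\hat p-p\|_\infty\le\gamma$, which has probability at least $9/10$. Rescaling $\gamma$ finishes the proof.
\end{proof}

\appendix

\section{Gaussian Data}\label{sec:gauss}

For Gaussians, we subsample by rotating the rows at random. Deleting a row then restricts an average to a random hyperplane. The following theorem controls such restrictions. We write $\sigma$ for the uniform probability measure on a unit sphere.

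\begin{thm}[{\cite[Theorem~5.1]{KR11}}]\label{thm:kr}
Let $B\subseteq S^{s-1}$ be measurable with $\sigma(B)>0$. Let $H$ be a uniformly random hyperplane through the origin, and let $\sigma_H$ be the uniform probability measure on its unit sphere. For $0<y<1$,
\[
\Pr\left[\left|\frac{\sigma_H(B\cap H)}{\sigma(B)}-1\right|\ge y\right]\le C\exp\left(-\frac{c\,s\,y}{\log(2/\sigma(B))}\right).
\]
\end{thm}

A \emph{frame} is an $s\times n_0$ matrix with orthonormal columns. The next lemma is proved by exposing one column at a time, much as Klartag and Regev pass from hyperplanes to smaller subspaces.

\begin{lem}\label{lem:frames}
Let $n_0\le s/2$. Let $f$ be a function on frames with $0\le f\le e^m$ and mean $1$. For a unit vector $u$, let $f_u$ be the mean of $f$ over the frames orthogonal to $u$. Then
\[
\sigma\{u:f_u<1/2\}\le e\cdot\exp\big(-cs/(n_0+m)\big).
\]
\end{lem}
\begin{proof}
Call the set $B$, and suppose $\sigma(B)=e^{-b}>0$. Let $Q=(q_1,\dots,q_{n_0})$ be a uniform frame. Let $M_j$ be the measure of $B$ in the unit sphere of $\{q_1,\dots,q_j\}^\perp$, divided by $\sigma(B)$. Generating an orthogonal pair $(Q,u)$ in either order shows that
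\[
\E[f(Q)M_{n_0}]=\E[f_u\mid u\in B]\le1/2 .
\]
Since $f$ has mean $1$, this implies $\E[f(Q)\,\one\{M_{n_0}<3/4\}]\ge1/3$.

Put $D_j=\min\{1,|M_j/M_{j-1}-1|\}$ if $M_0,\dots,M_{j-1}\ge3/4$, and $D_j=0$ otherwise. If $M_{n_0}<3/4$, then $\sum_jD_j\ge1/4$. Apply Theorem~\ref{thm:kr} inside $\{q_1,\dots,q_{j-1}\}^\perp$, which has dimension at least $s/2$. Integrating the tail bound gives
\[
\E[e^{\kappa D_j}\mid q_1,\dots,q_{j-1}]\le C,\qquad\text{where }\kappa=cs/(b+1).
\]
Hence $1/3\le e^m\,\Pr[\sum_jD_j\ge1/4]\le e^mC^{n_0}e^{-\kappa/4}$. So $\kappa=O(n_0+m)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Suppose first that the mean is zero. Redefine $\K a(x)=\E[a(Q^\top x)]$, where $Q$ is a uniform $|x|\times n_0$ frame. If the rows of $X$ are drawn from $\mathcal N(0,\Sigma)$, then $Q^\top X$ consists of $n_0$ independent rows from the same distribution. Use the mechanism and the parameters $\eta,R,n$ from the proof of Theorem~\ref{thm:main}, now with
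\[
s\ge C_\beta\,(n_0+m+R)\,R\log(2s).
\]
Only Proposition~\ref{prop:stable} needs a replacement.

Let $X$ have between $s-R$ and $s$ rows, and let $0\le\tilde a_t\le e^m\mu_t$. The matrix $X$ has the same law as $OX$ for an independent uniform orthogonal matrix $O$, and $\K\tilde a_t(OX)=\K\tilde a_t(X)$. Condition on $X$. Discard the answers with $\K\tilde a_t(X)\le\beta\mu_t$, which have total weight at most $\beta$. For any other $t$, the function
\[
f(Q)=\tilde a_t(Q^\top X)/\K\tilde a_t(X)
\]
has mean $1$ and is at most $e^m/\beta$. For a fixed set $D$, the ratio $\K\tilde a_t((OX)_{-D})/\K\tilde a_t(X)$ is the mean of $f$ over the frames in a uniformly random subspace of codimension $|D|$.

Apply Lemma~\ref{lem:frames} $|D|$ times, renormalizing $f$ after each step. Each successful step at most doubles its upper bound. So if $|X|-|D|\ge s-R$, the ratio is at least $2^{-|D|}$ except with probability
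\[
eR\exp\left(-\frac{cs}{n_0+m+\log(1/\beta)+R}\right).
\]
There are at most $(s+1)^R$ sets $D$, so by the choice of $s$ all of them succeed with probability at least $1-\beta$. Thus the answers with $\psi_t<\K\tilde a_t$ have expected total weight at most $2\beta$. The proof of Theorem~\ref{thm:main} now goes through. It gives distance $5\beta$ provided that $\tilde a_t\le a_t$ and $\sum_t\E[\tilde a_t]\ge1-2\beta$, where $\mu$ may be any probability vector.

For an unknown mean, we reduce to a centered Gaussian in dimension $d+1$. Split the rows into pairs $(x,x')$. For each pair draw $\omega\sim\mathcal N(0,1/\ell)$, where $\ell=C\log(n/\beta)$. If $|\omega|\le\sqrt2$, choose $c_1,c_2$ with $c_1+c_2=\omega$ and $c_1^2+c_2^2=1$, and form the row $(\omega,\,c_1x+c_2x')$. Otherwise form the zero row. Each old row affects one new row, so privacy is preserved. The new dataset is within total variation distance $\beta$ of a sample from the centered Gaussian $(\omega,\,\omega\theta+\Sigma^{1/2}\xi)$.

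Conversely, take a block of $\lceil2\ell\rceil$ rows $(\omega_i,z_i)$ from this centered Gaussian. Except with probability $e^{-c\ell}$ we have $\sum_i\omega_i^2\ge1$. We can then choose a unit vector $(c_i)$ with $\sum_ic_i\omega_i=1$, and $\sum_ic_iz_i$ has law $\mathcal N(\theta,\Sigma)$. Let $A'$ convert $n_0$ blocks in this way and run $A$. The input that it passes to $A$ is within distance $\beta$ of a true sample. Averaging $\min\{a_t,e^m\mu_t\}$ over the conversion gives functions $\tilde a_t$ for $A'$ with total mean at least $1-2\beta$. Apply the centered case to $A'$. The total distance is at most $5\beta+2\beta$.
\end{proof}

\begin{cor}\label{cor:gauss}
Let $T$ be a nonempty family of $k$-subsets of $[d]$, and let $\gamma,\eps,\delta\in(0,1]$. Put
\[
n_0=\frac{\sqrt{\log(2|T|)}\,\log(2d)}{\gamma}+\frac{\log(2d)}{\gamma^2}.
\]
There is an $(\eps,\delta)$-differentially private algorithm on $O\big(\frac{n_0}{\eps}\log^{O(1)}\frac{2n_0}{\eps\delta}\big)$ rows with the following guarantee. For every Gaussian $\mathcal N(\theta,\Sigma)$ with all $\Sigma_{jj}\le1$, with probability at least $2/3$ it outputs a set $t\in T$ such that $\sum_{j\in t}\theta^j$ is within $\gamma k$ of optimal.
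\end{cor}
\begin{proof}
For a distribution $\mu$ on $T$, let $x(\mu)=\E_{t\sim\mu}[\one_t/k]$, which is a distribution on $[d]$. Write $\Ent$ for Shannon entropy. For $w\in\R^d$, let $\mu_w$ maximize
\[
J_w(\mu)=\langle w,x(\mu)\rangle+\lambda_1\,\Ent(\mu)+\lambda_2\,\Ent(x(\mu)),\qquad
\lambda_1=\frac{\gamma}{\log(2|T|)},\quad\lambda_2=\frac{\gamma}{\log(2d)} .
\]
The maximizer has full support, so first-order optimality gives
\[
J_w(\mu_w)-J_w(\mu)=\lambda_1\KL(\mu\,\|\,\mu_w)+\lambda_2\KL\big(x(\mu)\,\|\,x(\mu_w)\big).
\]
Add this identity for $(w,\mu_{w'})$ and for $(w',\mu_w)$, and apply Pinsker's inequality. With $y=\|x(\mu_w)-x(\mu_{w'})\|_1$, we get
\[
\lambda_1\KL(\mu_w\,\|\,\mu_{w'})\le\|w-w'\|_\infty\,y-\lambda_2y^2\le\frac{\|w-w'\|_\infty^2}{4\lambda_2}.
\]

Let $A$ draw its answer from $\mu_{\bar Y}$, where $Y$ has $\lceil n_0\rceil$ rows. We have $\E\|\bar Y-\theta\|_\infty^2=O(\log(2d)/n_0)$. The expected error of $A$ is therefore at most $k(2\gamma+2\,\E\|\bar Y-\theta\|_\infty)=O(\gamma k)$. The mutual information between $Y$ and its answer is at most
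\[
\E\big[\KL(\mu_{\bar Y}\,\|\,\mu_\theta)\big]=O\left(\frac{\log(2|T|)\log^2(2d)}{\gamma^2n_0}\right)=O(n_0).
\]
Rescale $\gamma$ so that, by Markov's inequality, $A$ succeeds with probability $9/10$. Then apply Lemma~\ref{lem:mem} and Theorem~\ref{thm:gauss} with $\beta=1/100$.
\end{proof}

\end{document}
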